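# The J-equation at the minimal slope: existence, uniqueness and partial regularity without stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fu proved that the minimal J-slope of a pair of Kähler classes equals the topological slope exactly when the pair is semistable. We give exact variational formulas for the minimal slope of every pair. We prove that the J-equation with this slope has a unique solution among Kähler currents, as conjectured by Datar, Mete and Song. The solution is smooth outside a proper analytic subset, and the J-flow converges to it from every initial metric. No stability, symmetry or projectivity is assumed.

## 1. Introduction

Let $X$ be a connected compact Kähler manifold of dimension $n\ge2$. Let $\omega$ be a Kähler form with class $\beta$, and let $\alpha$ be a big class, for example a Kähler class. The *minimal slope* is
$$\zeta=\zeta_{\min}(\alpha,\beta)=\inf\ n\,\frac{L^{n-1}\cdot\pi^*\beta}{L^n}.$$
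The infimum runs over Kähler modifications $\pi:Y\to X$ and big and nef classes $L=\pi^*\alpha-[D]$, with $D$ an effective $\mathbb R$-divisor.

For Kähler $\alpha$, put $\mu=n\,\alpha^{n-1}\cdot\beta/\alpha^n$. The pair is *semistable* if $d\,\alpha^{d-1}\cdot\beta\cdot V\le\mu\,\alpha^d\cdot V$ for all subvarieties $V$ of dimension $1\le d<n$.

Datar, Mete and Song [DMS] made two conjectures for Kähler pairs (Conjectures 1 and 2 in [Fu]).

1. Semistability is equivalent to $\zeta=\mu$.
2. For every pair there is a unique Kähler current $T\in\alpha$ such that, in terms of non-pluripolar products,
$$n\langle T^{n-1}\rangle\wedge\omega=\zeta\,\langle T^n\rangle.\tag{J}$$

### Previous results

- **Stable pairs.** Smooth solvability was characterized numerically by G. Chen [GC], Datar–Pingali [DP] and Song [So]. The J-flow then converges smoothly, by Song–Weinkove [SW].
- **Semistable pairs.** Fang–Lai–Song–Weinkove [FLSW] treated a boundary case on surfaces. Murakami solved (J) in all dimensions (see [Fu, Theorem 2]). As I recall, his work also gives uniqueness and weak convergence of the flow in this case. Fu [Fu] proved Conjecture 1. For invariant semistable toric data, he also proved smoothness on the open orbit.
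- **Unstable pairs.** Surfaces and examples with Calabi symmetry are treated in [DMS]. The general case is recorded as open in [Fu].

I could not search the literature. I know of no later result covering general unstable pairs in dimension at least three.

### New results

For a positive definite $(1,1)$-form $A$ with eigenvalues $\lambda_1\le\dots\le\lambda_n$ relative to $\omega$, set
$$F(A)=\operatorname{tr}_A\omega=\sum_{i=1}^n\lambda_i^{-1},\qquad P(A)=\sum_{i=1}^{n-1}\lambda_i^{-1}.$$
Set $F=P=+\infty$ on all other real $(1,1)$-forms. For a positive $(1,1)$-current $S$, let $S_{ac}$ be its absolutely continuous part. If $S$ is closed, put
$$M_k(S)=\langle S^k\rangle\wedge\omega^{n-k},\qquad V_k(S)=\int_XM_k(S).$$

**Theorem A.** *Let $\alpha$ be big.*

1. *With $S$ ranging over closed positive currents in $\alpha$, and $\theta$ over smooth closed forms in $\alpha$,*
$$\zeta=\min_S\ \operatorname*{ess\,sup}_XF(S_{ac})=\sup_\theta\ \inf_XF(\theta)=\min_{V_n(S)>0}\frac{nV_{n-1}(S)}{V_n(S)}.$$
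2. *Exactly one Kähler current $T\in\alpha$ solves (J). It satisfies $T\ge\omega/\zeta$ and attains both minima. No Kähler current in $\alpha$ solves (J) with a smaller constant.*

**Theorem B.** *Let $\alpha$ be Kähler. There is a proper analytic subset $Z\subset X$, depending only on $(\alpha,\omega)$, such that $T$ is a smooth Kähler metric on $X\setminus Z$. For every initial Kähler metric in $\alpha$, the J-flow converges to $T$ as currents on $X$ and in $C^\infty_{\rm loc}(X\setminus Z)$.*

Fu's theorem decides when $\zeta=\mu$. Theorem A identifies $\zeta$ for all pairs, extends his slope inequality to all positive currents with the optimal constant, and proves Conjecture 2. Theorem B goes beyond that conjecture. We also add two conditions to Fu's equivalence.

**Corollary C.** *For Kähler $\alpha$, the following are equivalent: (i) the pair is semistable; (ii) $\zeta=\mu$; (iii) $V_n(T)=\alpha^n$; (iv) all Lelong numbers of $T$ vanish.*

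### Sources of the methods

The use of envelopes to bound slopes is Fu's idea. Section 3 is a nonlinear version of Lamari's Hahn–Banach argument [La], followed by a linear equation as in Yang [Ya]. Section 5 shows that Demailly's approximation [De1] preserves upper bounds on $F$ and $P$. Section 6 combines G. Chen's twisted operator with a Cauchy–Schwarz device of Chiose and Popovici [Chi, Po]. Section 7 uses the estimate of Song–Weinkove with a singular barrier, in the manner of Tsuji.

## 2. Preliminaries

Write $dd^c=i\partial\bar\partial$. Fix a smooth form $\chi\in\alpha$ and put $\chi_u=\chi+dd^cu$.

For $A>0$, the number $F(A)$ is the maximum of $\sum_i|\xi_i|_A^2$ over $\omega$-orthonormal families of $n$ covectors of type $(1,0)$. The same holds for $P(A)$ with $n-1$ covectors. Hence $F$ and $P$ are convex, nonincreasing and homogeneous of degree $-1$ in $A$. They are nondecreasing and homogeneous of degree $1$ in $\omega$. Moreover, $F$ is strictly decreasing, $P\le F\le2P$, and $P(A)\le c$ implies $A\ge\omega/c$.

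We use the following consequence of Jensen's inequality and Lebesgue differentiation.

**(M)** Let $\mathcal C_0$ be a closed convex set of constant $(1,1)$-forms on $\mathbb C^n$, stable under adding semipositive forms. A positive current $S$ has $S_{ac}\in\mathcal C_0$ a.e. if and only if all its mollifications take values in $\mathcal C_0$. In particular, this condition passes to weak limits.

We also use these published results.

**(P1)** Non-pluripolar products are multilinear, local in the plurifine topology, and put no mass on pluripolar sets. If $R$ has minimal singularities in a big and nef class $L$, then $\langle R^k\rangle$ represents $L^k$ [BEGZ, §1].

**(P2)** In a big class, a less singular current has masses $V_k$ at least as large as a more singular one. Let $\theta$ be smooth with big class, let $u$ be $\theta$-psh with positive mass, and put
$$\phi=\big(\sup\{v\in\operatorname{PSH}(X,\theta):v\le0,\ v\le u+O(1)\}\big)^*.$$
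Then $V_k(\theta+dd^c\phi)=V_k(\theta+dd^cu)$ for all $k$, and $\langle(\theta+dd^c\phi)^n\rangle\le\mathbf 1_{\{\phi=0\}}\theta^n$ [DDL, Theorems 1.1, 2.3, 3.8 and Remark 2.5].

**(P3)** If $u$ is bounded and psh, $\eta$ is a constant Kähler form, and $(dd^cu)^n\ge g\eta^n$ with $0\le g\in L^1$, then $dd^cu\wedge\eta^{n-1}\ge g^{1/n}\eta^n$ (Kołodziej; see [Di]).

**Lemma 1.** *Let $u,v$ be quasi-psh and put $p=e^u/(e^u+e^v)$. Almost everywhere,*
$$(dd^c\log(e^u+e^v))_{ac}\ge p(dd^cu)_{ac}+(1-p)(dd^cv)_{ac}+p(1-p)\,i\partial(u-v)\wedge\bar\partial(u-v).\tag{1}$$
*With $q=1,\frac12,0$ on $\{u>v\},\{u=v\},\{u<v\}$ respectively,*
$$(dd^c\max(u,v))_{ac}\ge q(dd^cu)_{ac}+(1-q)(dd^cv)_{ac}.\tag{2}$$

*Proof.* Work locally, and add the same smooth function to $u$ and $v$ to make both psh. For smooth functions, (1) is an identity. Apply it to mollifications of $u,v\in W^{1,1}_{\rm loc}$. The right sides are semipositive and converge a.e. By Fatou's lemma, the current $dd^c\log(e^u+e^v)$ dominates the right side of (1).

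For (2), apply this inequality of currents to $ku,kv$, drop the gradient term, divide by $k$, and let $k\to\infty$. ∎

The next lemma is close to results in [GLZ].

**Lemma 2.** *Let $S$ be a closed positive $(1,1)$-current.*

(a) *The absolutely continuous part of $M_k(S)$ is $S_{ac}^k\wedge\omega^{n-k}$.*

(b) *If $F(S_{ac})\le c$ a.e., then $nM_{n-1}(S)\le cM_n(S)$.*

*Proof.* Write $S=dd^cu$ locally.

(a) It suffices to treat $k=n$, since we can then apply the result to $S+t\omega$ and compare coefficients in $t$.

Put $u_j=\max(u,-j)$. Mollification, Bedford–Taylor convergence and Fatou's lemma give $(dd^cu_j)^n\ge((dd^cu_j)_{ac})^n$. Restrict to $\{u>-j\}$, use (2), and let $j\to\infty$. This gives $M_n(S)\ge S_{ac}^n$.

Conversely, let $g\,dV$ be the absolutely continuous part of $M_n(S)$, with $dV$ Euclidean. Let $\eta$ be a constant Kähler form with $\eta^n=dV$. By (P3),
$$dd^cu_j\wedge\eta^{n-1}\ge\mathbf 1_{\{u>-j\}}g^{1/n}dV.$$
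Let $j\to\infty$ and take absolutely continuous parts to get $S_{ac}\wedge\eta^{n-1}\ge g^{1/n}dV$. The infimum over a countable dense set of such $\eta$ gives $(S_{ac}^n/dV)^{1/n}\ge g^{1/n}$.

(b) Given $\sigma>0$, work on a small ball where $\omega_0\le\omega\le(1+\sigma)\omega_0$ with $\omega_0$ constant. Put $F_0(A)=\operatorname{tr}_A\omega_0$. Choose $K$ with $F_0(K\,dd^c|z|^2)\le c$, and set $v_j=\max(u,K|z|^2-j)$.

By (2) and (M), the mollifications of $dd^cv_j$ satisfy $F_0\le c$. Bedford–Taylor convergence gives
$$n(dd^cv_j)^{n-1}\wedge\omega_0\le c(dd^cv_j)^n.$$
Restrict to $\{u>K|z|^2-j\}$ and let $j\to\infty$. We obtain $nM_{n-1}(S)\le(1+\sigma)cM_n(S)$ on each such ball, hence on $X$. Let $\sigma\to0$. ∎

**Lemma 3.** *Let $\theta$ be a smooth closed form with big class, and let $S$ be a closed positive current in that class with $V_n(S)>0$. There is a closed positive current $R$ in the same class such that:*

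- *$V_k(R)=V_k(S)$ for all $k$;*
- *$M_n(R)$ is absolutely continuous;*
- *at almost every point, either $R_{ac}^n=0$ or $R_{ac}\le\theta$.*

*Proof.* Take $R=\theta+dd^c\phi$ from (P2). The first two properties follow at once. By Lemma 2(a), $R_{ac}^n=0$ a.e. on $\{\phi<0\}$. Applying (2) to $\max(\phi,0)=0$ gives $(dd^c\phi)_{ac}\le0$ a.e. on $\{\phi=0\}$. ∎

## 3. A duality alternative

Call a closed subset $\mathcal C$ of the bundle of real $(1,1)$-forms *admissible* if:

- each fibre $\mathcal C_x$ is a nonempty convex set of semipositive forms, stable under adding semipositive forms;
- $A+\varepsilon\omega$ lies in the interior of $\mathcal C$ whenever $A\in\mathcal C$ and $\varepsilon>0$.

The sets $\{F\le c\}$ and $\{P\le c\}$ are admissible for $c>0$.

**Proposition 4.** *Let $\mathcal C$ be admissible. The set of closed positive currents $S\in\alpha$ with $S_{ac}\in\mathcal C$ a.e. is weakly compact. If it is empty, there are a smooth form $\theta\in\alpha$ and a smooth positive definite $(n-1,n-1)$-form $\Omega$ with $dd^c\Omega=0$ such that*
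$$\theta_x\wedge\Omega_x<A\wedge\Omega_x\qquad\text{for all }x\in X,\ A\in\mathcal C_x.\tag{3}$$
*In particular, $\theta_x\notin\mathcal C_x$ for every $x$.*

*Proof.* Let $\mathcal K$ be the convex set of all positive $(1,1)$-currents $S$, not necessarily closed, with $S_{ac}\in\mathcal C$ a.e. For a smooth $\Omega>0$, put
$$h_\Omega(x)=\min_{A\in\mathcal C_x}\frac{A\wedge\Omega}{\omega^n}.$$
This function is lower semicontinuous because $\mathcal C$ is closed and $\Omega>0$. If $A$ is a minimizer at $x$, then $A+\varepsilon\omega$ extends to a local smooth section of $\mathcal C$. So $h_\Omega$ is continuous. Patching such sections by a partition of unity gives
$$\inf_{S\in\mathcal K}\int S\wedge\Omega=\int h_\Omega\,\omega^n.\tag{4}$$

*Step 1: $\mathcal K$ is weakly closed.* A weak limit $S$ of elements of $\mathcal K$ satisfies $S\wedge\Omega\ge h_\Omega\omega^n$ as measures. Hence $S_{ac}\wedge\Omega\ge h_\Omega\omega^n$ a.e., simultaneously for a countable dense family of $\Omega>0$.

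A form outside $\mathcal C_x$ is strictly separated from $\mathcal C_x$ by some $\Omega_x$, which must be semipositive. Adding a small multiple of $\omega^{n-1}$ preserves the separation. Thus $S_{ac}\in\mathcal C$ a.e. The compactness assertion follows, since positive currents in $\alpha$ have fixed mass.

*Step 2: separation.* Let $W$ be the space of smooth real $dd^c$-closed $(n-1,n-1)$-forms. The image of $\mathcal K$ in $W^*$ is convex. It is also weak-* closed. Indeed, $\omega^{n-1}\in W$, so a net whose images converge has eventually bounded mass, and hence has a subnet converging in $\mathcal K$.

Suppose that some $S\in\mathcal K$ has the same image as $\chi$. Solve the Poisson equation $(S-\chi-dd^cu)\wedge\omega^{n-1}=0$ for a distribution $u$. By another Poisson equation, every smooth real $(n-1,n-1)$-form is the sum of an element of $W$ and a form $g\omega^{n-1}$. The current $S-\chi-dd^cu$ annihilates both summands. So $S=\chi_u\in\alpha$, contrary to the hypothesis.

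Hahn–Banach therefore gives $\Omega\in W$ with
$$\int\chi\wedge\Omega<\inf_{S\in\mathcal K}\int S\wedge\Omega.$$
Since $\mathcal K$ is stable under adding positive forms, $\Omega\ge0$. After adding a small multiple of $\omega^{n-1}$, we may assume $\Omega>0$.

*Step 3: a linear equation.* By (4), there is a smooth function $g<h_\Omega$ with $\int g\,\omega^n=\int\chi\wedge\Omega$. The elliptic operator $w\mapsto dd^cw\wedge\Omega/\omega^n$ has index zero, and its kernel consists of the constants. Since $dd^c\Omega=0$, its range is exactly the space of functions of mean zero. So we can solve $\chi_w\wedge\Omega=g\,\omega^n$. Take $\theta=\chi_w$. ∎

## 4. The equation at the critical constant

Define
$$c_*=\inf_S\ \operatorname*{ess\,sup}_XF(S_{ac}),$$
over closed positive currents $S\in\alpha$. This number is finite because $\alpha$ is big. It is positive because $F(S_{ac})\le c$ implies $S\ge\omega/c$, and hence $\alpha\cdot\beta^{n-1}\ge\beta^n/c$. By the compactness in Proposition 4, the infimum is attained.

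**Proposition 5.** *Theorem A holds with $c_*$ in place of $\zeta$.*

*Proof.* Suppose $\theta\in\alpha$ is smooth and $F(\theta)\ge c>0$ everywhere. Given $S\in\alpha$ with $V_n(S)>0$, take $R$ from Lemma 3. In both cases of that lemma, $nR_{ac}^{n-1}\wedge\omega\ge cR_{ac}^n$. Since $M_n(R)$ is absolutely continuous, Lemma 2(a) gives
$$nV_{n-1}(S)\ge cV_n(S).\tag{5}$$
For every $0<c<c_*$, Proposition 4 provides such a $\theta$. Hence (5) holds with $c=c_*$.

*Existence.* Let $T$ be any minimizer in the definition of $c_*$. Then $T\ge\omega/c_*$, so $V_n(T)>0$. Lemma 2(b) gives $nM_{n-1}(T)\le c_*M_n(T)$, and (5) gives the opposite inequality for the total masses. Therefore
$$nM_{n-1}(T)=c_*M_n(T),\qquad F(T_{ac})=c_*\ \text{ a.e.},\tag{6}$$
where the second identity follows from Lemma 2(a).

Applying (5) to $T$ shows that $\inf_XF(\theta)\le c_*$ for every $\theta$. This proves all the variational formulas.

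*Uniqueness.* If a Kähler current $S\in\alpha$ solves $nM_{n-1}(S)=cM_n(S)$, then $F(S_{ac})=c$ a.e. by Lemma 2(a). Hence $c\ge c_*$, and $S$ is a minimizer if $c=c_*$.

It remains to show that two minimizers $\chi_u,\chi_v$ coincide. Put $w=\log(e^u+e^v)$, which is $\chi$-psh. By (1), convexity and strict monotonicity, $F((\chi_w)_{ac})\le c_*$ a.e., with strict inequality at almost every point where $\partial(u-v)\ne0$. So $\chi_w$ is a minimizer and satisfies (6). Thus $d(u-v)=0$ a.e. Since $u-v\in W^{1,1}(X)$, it is constant. ∎

## 5. Bergman approximation and the proof of Theorem A

Let $\phi$ be psh near a closed ball $\bar B\subset\mathbb C^n$. Put
$$K_\phi(x)=\sup\Big\{|f(x)|^2:f\in\mathcal O(B),\ \|f\|^2:=\int_B|f|^2e^{-\phi}dV\le1\Big\}.$$
Recall that $K_\phi$ is real analytic and $\log K_\phi$ is psh. Locally, $K_\phi$ is comparable to $\sum|g_i|^2$, where the $g_i$ generate the nonzero coherent ideal $\mathcal I(\phi)$ of germs $g$ with $|g|^2e^{-\phi}\in L^1_{\rm loc}$ (see [De1, §3]).

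We use Hörmander's estimate [De2, Ch. VIII]: if $\phi$ is smooth and strictly psh and $\bar\partial\gamma=0$, the minimal solution of $\bar\partial v=\gamma$ satisfies $\|v\|^2\le\int_B|\gamma|^2_{dd^c\phi}e^{-\phi}dV$.

**Lemma 6.** *Let $G$ be $F$ or $P$, defined using a constant Kähler form. If $G((dd^c\phi)_{ac})\le c$ a.e. near $\bar B$, then $G(dd^c\log K_\phi)\le c$ on $\{K_\phi>0\}$.*

*Proof.* First let $\phi$ be smooth. Fix $x\in B$, and let $k$ be the reproducing kernel at $x$, normalized by $\|k\|=1$. Then $|k(x)|^2=K_\phi(x)$, and $k$ is orthogonal to the holomorphic $L^2$ functions vanishing at $x$.

Let $\ell\not\equiv0$ be a complex affine function with $\ell(x)=0$. For every holomorphic $L^2$ function $f$,
$$\langle f,\bar\ell k\rangle=\langle\ell f,k\rangle=0.$$
So $\bar\ell k$ is the minimal solution of $\bar\partial v=k\,d\bar\ell$, and
$$\|\ell k\|^2\le\int_B|d\ell|^2_{dd^c\phi}\,|k|^2e^{-\phi}dV.$$

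The functions $k$ and $\ell k/\|\ell k\|$ are orthonormal. Hence $K_\phi\ge|k|^2(1+|\ell|^2/\|\ell k\|^2)$, with equality at $x$. The form $H=dd^c\log K_\phi(x)$ therefore satisfies $H\ge i\,d\ell\wedge d\bar\ell/\|\ell k\|^2$. As $\ell$ is arbitrary, $H>0$ and
$$|d\ell|_H^2\le\|\ell k\|^2\le\int_B|d\ell|^2_{dd^c\phi}\,|k|^2e^{-\phi}dV.$$
Sum over an orthonormal family of $n$ or $n-1$ covectors $d\ell$. Since $|k|^2e^{-\phi}dV$ is a probability measure, $G(H)\le c$.

In general, take mollifications $\phi_\nu\downarrow\phi$. They satisfy the hypothesis by (M). The functions $K_{\phi_\nu}$ decrease and dominate $K_\phi$. Their extremal functions at a given point form a normal family, and any limit has $\phi$-norm at most $1$ by Fatou's lemma. Thus $K_{\phi_\nu}\downarrow K_\phi$, and (M) finishes the proof. ∎

**Proposition 7.** *Let $S=\chi_u\ge0$ satisfy $F(S_{ac})\le c_1$ and $P(S_{ac})\le c_2$ a.e. For every $\varepsilon>0$ there are an integer $m\geq 1$ and a $\chi$-psh function $\psi$ such that:*

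- *locally $\psi=\frac1m\log\sum|g_i|^2+O(1)$, where the $g_i$ generate $\mathcal I(mu)$;*
- *outside the zero set $Z_\psi$ of this ideal, $\psi$ is smooth, $F(\chi_\psi)\le c_1+\varepsilon$ and $P(\chi_\psi)\le c_2+\varepsilon$.*

*Proof.* We follow Demailly's gluing. Fix $\sigma>0$. Choose finitely many coordinate balls $B_j''\Subset B_j'\Subset B_j$, with the $B_j''$ covering $X$. Arrange that near $\bar B_j$ we have $\chi=dd^c\rho_j$ and $\omega_j\le\omega\le(1+\sigma)\omega_j$, with $\omega_j$ constant. On $B_j$, set
$$w_j=\tfrac1m\log K_{m(\rho_j+u)}-\rho_j.$$
By Lemma 6, outside $Z_\psi$,
$$F(\chi_{w_j})\le(1+\sigma)c_1,\qquad P(\chi_{w_j})\le(1+\sigma)c_2.\tag{7}$$

We claim that $w_k\le w_j+C/m$ on $B_j'\cap B_k'$, with $C$ independent of $m$. Each point $x$ of this set is the centre of a ball $U\subset B_j\cap B_k$ of fixed radius. On $U$, write $\rho_j-\rho_k=2\operatorname{Re}h$ with $h$ holomorphic. Let $f$ have norm one in the $k$-th space. Let $\tau$ be a cutoff supported in $U$ and equal to $1$ on the ball of half the radius.

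Solve $\bar\partial v=fe^{mh}\bar\partial\tau$ on $B_j$ by Hörmander's theorem, with weight
$$m(\rho_j+u)+2n\log|z-x|+|z|^2.$$
The logarithmic pole forces $v(x)=0$. Also $|fe^{mh}|^2e^{-m(\rho_j+u)}=|f|^2e^{-m(\rho_k+u)}$. So $\tau fe^{mh}-v$ is holomorphic, takes the value $f(x)e^{mh(x)}$ at $x$, and has $j$-th norm bounded independently of $m$ and $x$. This proves the claim.

Choose smooth functions $-1\le\eta_j\le0$, equal to $0$ on $B_j''$ and to $-1$ near $\partial B_j'$. Let $\psi(x)$ be the regularized maximum, with parameter $1/m$ [De2, I.5.18], of the numbers
$$w_j(x)+(C+3)\eta_j(x)/m\qquad(j\text{ such that }x\in B_j').$$
Near $\partial B_j'$, the $j$-th entry is at least $3/m$ below another entry, so it does not contribute. Thus $\psi$ is smooth off $Z_\psi$ and has the stated singularities.

The regularized maximum is convex, is nondecreasing, and commutes with adding constants. Hence, pointwise off $Z_\psi$, we have $\chi_\psi\ge A-C'\omega/m$, where $A$ is a convex combination of the $\chi_{w_j}$ and $C'$ is independent of $m$. The form $A$ satisfies the bounds (7), so
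$$\chi_\psi\ge\big(1-C'(1+\sigma)c_1/m\big)A.$$
Choose $\sigma$ small and then $m$ large. Since $\psi$ is bounded above, it extends across $Z_\psi$ as a $\chi$-psh function. ∎

**Proof of Theorem A.** By Proposition 5, it suffices to prove $\zeta=c_*$.

Given a test class $L=\pi^*\alpha-[D]$, take $R\in L$ with minimal singularities and put $S=\pi_*(R+[D])\in\alpha$. By (P1), $V_k(S)=L^k\cdot\pi^*\beta^{n-k}$. So (5) gives $\zeta\ge c_*$.

Conversely, apply Proposition 7 to $T$ with $c_1=c_2=c_*$. Principalize $\mathcal I(mu)$ by a composition $\pi:Y\to X$ of blow-ups with smooth centres. Then $Y$ is Kähler and $\pi^*\chi_\psi=[D]+R$, where $D$ is an effective $\mathbb R$-divisor and $R\ge0$ has bounded local potentials.

The class $L$ of $R$ is nef, because $R$ has zero Lelong numbers [De1]. Bedford–Taylor products do not charge proper analytic sets, so
$$L^k\cdot\pi^*\beta^{n-k}=\int_{X\setminus Z_\psi}\chi_\psi^k\wedge\omega^{n-k}.$$
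Thus $L^n>0$, so the nef class $L$ is big (Demailly–Păun). Its slope is at most $c_*+\varepsilon$. Hence $\zeta\le c_*$. ∎

## 6. Strict barriers

From now on, $\alpha$ and $\chi$ are Kähler. A *barrier* is a closed positive current $\chi_\psi$ with the following properties. The function $\psi$ is smooth outside a proper analytic set $Z_\psi$, possibly empty, it tends to $-\infty$ along $Z_\psi$, and
$$\sup_{X\setminus Z_\psi}P(\chi_\psi)<\zeta.$$

The solution $T$ has $P(T_{ac})<\zeta$ a.e., but we need a uniform gap. We obtain one from a twisted inequality. Put
$$\kappa=\frac1{2\zeta},\qquad\delta_0=\frac{\kappa^{n-1}}{n+1},\qquad\det A=\frac{A^n}{\omega^n}.$$
For $A\ge\kappa\omega$ we have
$$\frac{\delta_0}{\det A}\le\frac1{(n+1)\lambda_n},\qquad\text{and so}\qquad F(A)\ge P(A)+\frac{\delta_0}{\det A}.\tag{8}$$

**Lemma 8.** *Let $f\ge-\delta_0$ be smooth with $\int f\omega^n=0$, and let $\zeta<c<2\zeta$. There is a closed positive current $S\in\alpha$ such that, almost everywhere,*
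$$S_{ac}\ge\kappa\omega,\qquad F(S_{ac})+\frac f{\det S_{ac}}\le c.$$

*Proof.* Put $G(A)=F(A)+f/\det A$ for $A\ge\kappa\omega$. Work in an $\omega$-unitary frame. For a Hermitian matrix $H$, put $E=A^{-1/2}HA^{-1/2}$. The derivatives of $G$ in the direction $H$ are
$$G'=-\operatorname{tr}(A^{-1}E)-\frac{f\operatorname{tr}E}{\det A},\qquad G''=2\operatorname{tr}(A^{-1}E^2)+f\,\frac{(\operatorname{tr}E)^2+\operatorname{tr}(E^2)}{\det A}.$$
By (8), $G''\ge\operatorname{tr}(E^2)/\lambda_n\ge0$, and $G'<0$ when $0\ne H\ge0$. Hence $\mathcal C=\{A\ge\kappa\omega:G(A)\le c\}$ is admissible.

Suppose the lemma fails. Proposition 4 gives a smooth $\theta\in\alpha$ that lies nowhere in $\mathcal C$. Apply Lemma 3 to the form $\theta-\kappa\omega$ and the Kähler current $T-\kappa\omega$. Call the resulting current $R'$, and put $R=R'+\kappa\omega$. By multilinearity, $V_k(R)=V_k(T)$ for all $k$.

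At almost every point, one of two cases holds.

- The least eigenvalue of $R_{ac}$ is $\kappa$. Then (8) gives $G(R_{ac})\ge P(R_{ac})\ge2\zeta>c$.
- We have $\kappa\omega\le R_{ac}\le\theta$. Then $R_{ac}\notin\mathcal C$, so again $G(R_{ac})>c$.

By Lemma 2(a), the signed measure
$$\nu=nM_{n-1}(R)-cM_n(R)+f\omega^n$$
therefore has nonnegative absolutely continuous part. Expanding in $R'$ gives
$$\nu=f\omega^n-cM_n(R')+\sum_{k=0}^{n-1}\binom nk\kappa^{n-1-k}(n-k-c\kappa)\,M_k(R').$$
Here $M_n(R')$ is absolutely continuous and $c\kappa<1$. So the singular part of $\nu$ is also nonnegative. But $\nu(X)=(\zeta-c)V_n(T)<0$, a contradiction. ∎

**Proposition 9.** *For every $\varepsilon>0$ there is a barrier with $F(\chi_\psi)<\zeta+\varepsilon$ on $X\setminus Z_\psi$.*

*Proof.* We first find $0<s<\zeta$ and a closed positive $S_0\in\alpha$ with $P((S_0)_{ac})\le\zeta-s$ a.e.

Suppose that no such current exists for a given $s$. Take $\theta$ and $\Omega$ from Proposition 4 for the set $\{P\le\zeta-s\}$. For every $A>0$, the form $P(A)A/(\zeta-s)$ belongs to this set. Hence
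$$(\zeta-s)\,\theta\wedge\Omega<P(A)\,A\wedge\Omega.\tag{9}$$

Write $\omega\wedge\Omega=b\,\omega^n$, and scale $\Omega$ so that $\int b\,\omega^n=\beta^n$. Fix $C_\chi$ with $\chi\le C_\chi\omega$. Then
$$I:=\int\theta\wedge\Omega=\int\chi\wedge\Omega\le C_\chi\beta^n.$$

Apply Lemma 8 with $f=\delta_0(b-1)$ and $c=\zeta+s$, and put $A=S_{ac}$. By (8),
$$P(A)\le\zeta+s-\delta_0b/\det A.$$
We also have $A\wedge\Omega\ge\kappa b\,\omega^n$ and $\int A\wedge\Omega\le\int S\wedge\Omega=I$. Finally, $\int A^n\le V_n(S)\le\alpha^n$. Integrating (9) and using Cauchy–Schwarz gives
$$2sC_\chi\beta^n\ge2sI\ge\delta_0\kappa\int\frac{b^2}{\det A}\,\omega^n\ge\delta_0\kappa\,\frac{(\beta^n)^2}{\alpha^n}.$$
This is impossible for small $s$, so $S_0$ exists.

For $0<\sigma<1$, put $S_\sigma=(1-\sigma)T+\sigma S_0$. Convexity and $F\le2P$ give
$$P((S_\sigma)_{ac})\le\zeta-\sigma s,\qquad F((S_\sigma)_{ac})\le(1+\sigma)\zeta.$$
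Choose $\sigma\zeta<\varepsilon/2$, and apply Proposition 7 with an error smaller than $\min(\sigma s,\varepsilon/2)$. ∎

Define $Z=\bigcap Z_\psi$, the intersection over all barriers. This is a proper analytic subset depending only on $(\alpha,\omega)$.

## 7. The flow and the proof of Theorem B

Let $\chi\in\alpha$ be any Kähler form. The J-flow
$$\dot\varphi_t=\zeta-F(\chi_t),\qquad\chi_t=\chi+dd^c\varphi_t,\qquad\varphi_0=0,$$
has a smooth solution for all $t\ge0$ [XC]. The choice of the additive constant $\zeta$ does not affect $\chi_t$.

At a point, take normal coordinates for $\omega$ that diagonalize $\chi_t$. The linearized operator is $\mathcal L=\sum_i\lambda_i^{-2}\partial_i\partial_{\bar i}$, and $F=F(\chi_t)$ satisfies $\partial_tF=\mathcal LF$. The maximum principle gives
$$F\le C_0,\qquad\chi_t\ge\omega/C_0,\qquad|\dot\varphi_t|\le C.\tag{10}$$

Put $\Lambda=\operatorname{tr}_\omega\chi_t$. We recall the standard inequality (see [SW])
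$$(\partial_t-\mathcal L)\log\Lambda\le C_1,\tag{11}$$
with $C_1>0$ independent of $t$. Indeed, differentiating the equation twice gives
$$(\partial_t-\mathcal L)\Lambda\le-\sum_{i,j,k}\frac{|\partial_k(\chi_t)_{i\bar j}|^2}{\lambda_i^2\lambda_j}+C(F+F^2\Lambda).$$
By Cauchy–Schwarz and $d\chi_t=0$, the sum is at least $\Lambda^{-1}\sum_i\lambda_i^{-2}|\partial_i\Lambda|^2$. Together with (10), this yields (11).

Put $a(t)=\max_X\varphi_t$.

**Proposition 10.** *For every barrier $\chi_\psi$ there are constants $C,N$ such that, on $X\setminus Z_\psi$ and for all $t\ge0$,*
$$\psi-C\le\varphi_t-a(t)\le0,\qquad\Lambda\le Ce^{-N\psi}.$$

*Proof.* Fix $\delta>0$ with $P(\chi_\psi)\le\zeta-4\delta$.

*Step 1: normalization.* The comparison principle gives $\varphi_{t+s}\le\varphi_s+a(t)$, so $a(t+s)\le a(t)+a(s)$.

By Theorem A, there is a smooth $w$ with $F(\chi_w)>\zeta-\delta/2$. At a spatial maximum of $\varphi_t-w$ we have $\chi_t\le\chi_w$, so $\dot\varphi_t<\delta/2$ there. Hence $a(t)\le\delta t/2+C$.

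Choose $\tau>0$ with $a(\tau)\le\delta\tau$, and put
$$\bar a(t)=\frac1\tau\int_t^{t+\tau}a(s)\,ds,\qquad v=\varphi_t-\bar a(t)-\psi.$$
Then $\bar a'\le\delta$ by subadditivity, and $|\bar a-a|\le C$ by (10). Compactness of normalized $\chi$-psh functions gives $\|v(\cdot,t)\|_{L^1}\le C$. Also $v\to+\infty$ along $Z_\psi$.

*Step 2: the second-order estimate.* Let $s_i$ be the diagonal entries of $\chi_\psi$ in the coordinates above. Since $1/s_i\le|dz_i|^2_{\chi_\psi}$, we have $\sum_{i<n}1/s_i\le P(\chi_\psi)$. Using $s_i\lambda_i^{-2}-2\lambda_i^{-1}\ge-1/s_i$ for $i<n$, we get
$$(\partial_t-\mathcal L)v=\zeta-\bar a'+\sum_i\Big(\frac{s_i}{\lambda_i^2}-\frac2{\lambda_i}\Big)\ge3\delta-\frac2{\lambda_n}.$$

Set $N=C_1/\delta$ and fix $t_1>0$. The function $\log\Lambda-Nv$ attains its maximum on $(X\setminus Z_\psi)\times[0,t_1]$. If this happens at a positive time, the last inequality and (11) give $\lambda_n\le1/\delta$ there. At time zero, $\Lambda$ is bounded. Writing $v_-$ for the minimum of $v$ on the same set, we conclude that
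$$\Lambda\le Ce^{N(v-v_-)}\qquad(0\le t\le t_1),\tag{12}$$
with $C$ independent of $t_1$.

*Step 3: a lower bound for $v_-$.* Suppose $v_-=v(x_0,t_0)$, and put $y=v(\cdot,t_0)-v_-\ge0$. With $\Delta=\operatorname{tr}_\omega dd^c$, (12) gives $\Delta y\le\Lambda\le C$ on $U=\{y\le1\}$.

Fix a smooth convex nonincreasing function $\gamma:[0,\infty)\to[0,1]$ with $\gamma(0)=1$ and $\gamma=0$ on $[1,\infty)$. Then $\gamma(y)$ extends smoothly by zero across $Z_\psi$, and $\Delta\gamma(y)\ge-C\mathbf 1_U$. Let $\mathcal G\ge0$ be a Green function of $\omega$. Green's formula gives
$$1=\gamma(y(x_0))\le C\int_U\big(1+\mathcal G(x_0,\cdot)\big)\,\omega^n.$$
The functions $\mathcal G(x_0,\cdot)$ are uniformly bounded in $L^p$ for some $p>1$. So the volume of $U$ has a uniform positive lower bound.

On $U$ we have $v(\cdot,t_0)\le v_-+1$. The $L^1$ bound from Step 1 now gives $v_-\ge-C$, independently of $t_1$. This is the first assertion. The second follows from (12) and $v\le C-\psi$. ∎

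**Proof of Theorem B.** By (10) and Proposition 10, on compact subsets of $X\setminus Z$ the metrics $\chi_t$ are uniformly equivalent to $\omega$, and $\varphi_t-a(t)$ and $\dot\varphi_t$ are bounded. There the equation is uniformly parabolic and concave in the complex Hessian. The interior Evans–Krylov estimate for such equations (see [Chu]) and Schauder theory give local bounds on all derivatives, uniformly for $t\ge1$.

Let $t_j\to\infty$. After passing to a subsequence,
$$\varphi_{t_j+s}-a(t_j)\longrightarrow\Phi_s\quad\text{in }C^\infty_{\rm loc}\big((X\setminus Z)\times\mathbb R\big).$$
We may assume that for $s=0$ the convergence also holds in $L^1(X)$, with $\Phi_0$ a $\chi$-psh function. It suffices to prove $\chi_{\Phi_0}=T$.

*The limit has constant trace.* Using $F\chi_t^n=n\chi_t^{n-1}\wedge\omega$ and integrating by parts, we obtain the usual energy identity
$$\frac d{dt}\int F^2\chi_t^n=-2\int\sum_i\lambda_i^{-2}|\partial_iF|^2\,\chi_t^n.$$
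The right side is therefore integrable over $[0,\infty)$. So $F(\chi_{\Phi_s})$ has zero spatial gradient on the connected set $X\setminus Z$. By $\partial_tF=\mathcal LF$, it is also independent of $s$. Call this constant $c$. Then
$$\Phi_s=\Phi_0+(\zeta-c)s,$$
and $c\ge\zeta$ by Theorem A(1).

*The constant is $\zeta$.* Given $\varepsilon>0$, take a barrier with $F(\chi_\psi)<\zeta+\varepsilon$ from Proposition 9. At a spatial minimum of $\varphi_t-\psi$ we have $\chi_t\ge\chi_\psi$, so $\dot\varphi_t>-\varepsilon$ there. Thus $\min_X(\varphi_t-\psi)+\varepsilon t$ is nondecreasing. Proposition 10 at time $t_j$ then gives
$$\varphi_{t_j+s}-a(t_j)\ge\psi-C-\varepsilon s\qquad(s\ge0),$$
with $C$ independent of $j$ and $s$. At a point outside $Z_\psi$, let $j\to\infty$ and then $s\to\infty$. We obtain $c\le\zeta+\varepsilon$. Hence $c=\zeta$.

So $\chi_{\Phi_0}$ is a minimizer in Proposition 5, and it equals $T$. This proves that $T$ is smooth on $X\setminus Z$. Since the sequence $t_j$ was arbitrary, the whole flow converges in both stated senses. ∎

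Passing to the limit in Proposition 10 also shows that, if $T=\chi_u$, then
$$u\ge\psi-C_\psi\qquad\text{for every barrier }\chi_\psi.\tag{13}$$

**Remark.** Suppose $X$ is toric and $\omega$ is invariant under the compact torus. By its definition, $Z$ is invariant under the compact torus. Being analytic, it is then invariant under $(\mathbb C^*)^n$, so it misses the open orbit. Thus Fu's toric regularity theorem holds without semistability.

## 8. Proof of Corollary C

The equivalence of (i) and (ii) is Fu's theorem.

**(i) implies (iii).** For $\varepsilon>0$, replacing $\beta$ by $\beta+\varepsilon\alpha$ increases the slope of a $d$-dimensional subvariety by $d\varepsilon$, and increases $\mu$ by $n\varepsilon$. The new pair is therefore uniformly stable. By [GC, So], there is a Kähler form $\chi_{w_\varepsilon}$ with
$$\operatorname{tr}_{\chi_{w_\varepsilon}}(\omega+\varepsilon\chi)=\mu+n\varepsilon.$$
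Since $\zeta=\mu$, this gives $P(\chi_{w_\varepsilon})\le\zeta+n\varepsilon$.

Fix a barrier $\chi_\psi$ and $0<\sigma<1$. For small $\varepsilon$, convexity shows that $\sigma\chi_\psi+(1-\sigma)\chi_{w_\varepsilon}$ is a barrier. By (13), $u\ge\sigma\psi-C_\sigma$. Monotonicity of masses gives
$$\alpha^n\ge V_n(T)\ge V_n\big((1-\sigma)\chi+\sigma\chi_\psi\big)\ge(1-\sigma)^n\alpha^n.$$
Let $\sigma\to0$.

**(iii) implies (iv).** A current of full mass in a Kähler class has zero Lelong numbers [GZ].

**(iv) implies (ii).** By Skoda's integrability theorem, all the ideals $\mathcal I(mu)$ are trivial. Proposition 7 then gives smooth Kähler forms in $\alpha$ with $F\le\zeta+\varepsilon$. Integrating yields $\mu\le\zeta+\varepsilon$ for every $\varepsilon>0$. The trivial test class gives $\zeta\le\mu$. ∎
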